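\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[plain]{fullpage}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Counting Weil polynomials of large degree \\ with non-maximal Galois group}
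\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11R32, 11G10, 11C08. Secondary: 11P21, 11N36.}
\keywords{Weil polynomials, Galois theory, square discriminant, isogeny classes, lattice points}

\begin{abstract} \noindent
A \emph{Weil $q$-polynomial} is a monic integer polynomial whose roots pair off into complex conjugates of absolute value $\sqrt q$. For fixed $q$ and degree $2g$ tending to infinity, we find an asymptotic formula for the proportion of these polynomials whose Galois group is smaller than $C_2\wr S_g$. For odd $g$ the typical exception is reducible, as in Van der Waerden's conjecture. For even $g$ it is irreducible and has square discriminant. In particular, almost all isogeny classes of abelian varieties of large dimension over a fixed finite field have maximal Galois group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and main result}
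Among monic integer polynomials of fixed degree and growing height, Van der Waerden \cite{VdW} expected almost all of those with non-maximal Galois group to be reducible. Bhargava \cite{Bhargava} proved that the two counts have the same order of magnitude. A functional equation changes the answer: for reciprocal and twisted reciprocal polynomials of fixed degree, the dominant exceptions are those with square discriminant \cite{ABO, AO, OD}. Much less is known when the degree grows, even for independent coefficients; see \cite{BBK, Hokken, HK}.

This paper treats a family in which the degree grows and the coefficients are strongly dependent. Fix a prime power $q=p^e$. Let $\W_g$ be the set of \emph{Weil polynomials}
\[
f(X)=\prod_{j=1}^g (X^2-\beta_jX+q)\in\Z[X], \qquad \beta_j\in[-2\sqrt q,2\sqrt q],
\]
and let $N_g$ be its size. The characteristic polynomial of Frobenius of any $g$-dimensional abelian variety over $\FF_q$ lies in $\W_g$. The Galois group $G_f$ embeds in $C_2\wr S_g$, and we call $f$ \emph{generic} if it is the whole group.

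For fixed $g$ and large $q$, Kowalski \cite{Kowalski} showed with the large sieve that most Weil polynomials are generic; see \cite[Proposition~2.14]{MYAG} for a bound $O(p^{-1/4}\log p)$ over prime fields. Dupuy, Kedlaya, Roe and Vincent \cite{DKRV} ask how the Galois groups are distributed, and tabulate them for $g\leq6$. For fixed $q$ one has $N_g=q^{(1+o(1))g^2/4}$ by \cite{DH, LT}. In this regime Lee \cite{Lee} proved that the proportion of simple isogeny classes has upper limit $1$, and conjectured that it converges to $1$. We know of no earlier proof that a positive proportion of $\W_g$ is generic as $g\to\infty$. Our main result solves Van der Waerden's problem for this family.

\begin{theorem}\label{thm:main}
Draw $f$ uniformly from $\W_g$, and put
\[
a_q=\frac{2\lfloor 2\sqrt q\rfloor+1}{2\sqrt\pi},\qquad
c_q=\frac{3\log q}{2\sqrt2\,\pi^2}\Bigl(1+e\,\frac{p-1}{p+1}\Bigr).
\]
As $g\to\infty$,
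\[
\Prob(f\text{ is not generic})\sim
\begin{cases} a_q\sqrt g\,q^{-g/2} & \text{for odd } g,\\ c_q\,g\,q^{-g/2} & \text{for even } g.\end{cases}
\]
The exceptions are distributed as follows.
\begin{enumerate}
\item The probability that $f$ is reducible is $\sim a_q\sqrt g\,q^{-g/2}$.
\item The probability that $f$ is irreducible with $G_f=(C_2\wr S_g)\cap A_{2g}$ is zero for odd $g$, and is $\sim c_q\,g\,q^{-g/2}$ for even $g$.
\item The probability that $f$ is irreducible and $G_f$ is any other proper subgroup of $C_2\wr S_g$ is $O(q^{-g})$.
\end{enumerate}
\end{theorem}

So Van der Waerden's prediction holds along odd $g$ and fails along even $g$. The failure sets in late: for $q=2$, the main term in (b) passes the one in (a) only near $g=200$.

\subsection*{Outline}
Weil polynomials are the lattice points in a non-convex region $V\subset\R^g$. The lattice is coarse in its first coordinates and exponentially fine in its last. In \S\ref{sec:region} we discard the points whose roots are badly distributed, and push the others away from the boundary of $V$ by an imaginary shift in the manner of de Bruijn \cite{dB}. In \S\ref{sec:lattice} we compare lattice sums with integrals by letting the roots flow. Such changes of variables are familiar from Johansson's work on random matrices \cite{Johansson}.

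In \S\ref{sec:square} we count square discriminants. They correspond to points on a conic \cite{AO, OD}, over which we sum a density cell by cell; this is the technique of Hokken \cite{Hokken} for reciprocal Littlewood polynomials. The other groups are treated in \S\ref{sec:other}. There we combine high moments of the square sieve \cite{HB} with repeated Van der Corput differencing (compare \cite{GR, Pierce}). The character sum that results is bounded through the vanishing of cohomology, as are the M\"obius sums in \cite{SS}. The two theorems are proved in \S\ref{sec:main} and \S\ref{sec:isogeny}.

\subsection*{Counting isogeny classes}
Honda--Tate theory turns Theorem~\ref{thm:main} into a statement about abelian varieties. It contains Lee's conjecture \cite[Conjecture~1.4]{Lee}.

\begin{theorem}\label{thm:isogeny}
Apart from a proportion $O(gq^{-g/2})$, the isogeny classes of $g$-dimensional abelian varieties over $\FF_q$ have generic Weil polynomial, are absolutely simple, and have angle rank $g$. If $q$ is prime, then Theorem~\ref{thm:main} holds unchanged for a uniformly drawn isogeny class.
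\end{theorem}

\subsection*{Notation}
Throughout, $g$ is large and implied constants may depend on $q$. For vectors, $\|\cdot\|$ is the maximum norm. The discriminant is denoted by $\Delta$. We attach to $f\in\W_g$ the polynomial $h(T)=\prod_j(T-\beta_j)\in\Z[T]$, and we set
\[
H=q^{g/2},\quad n=\lfloor g/2\rfloor,\quad J=g-n,\quad K=\lfloor g^{0.6}\rfloor,\quad L=\lfloor\log^2g\rfloor,\quad \delta=\exp(-g^{0.57}).
\]
The symbol $\ee$ stands for any quantity of absolute value at most $\exp(-g^{1.09}+O(g\log g))$. It absorbs factors of size $g^{O(g)}$.

\section{The region of Weil polynomials}\label{sec:region}

For $b\in\R^g$, write
\[
F_b(z)=1+b_1z+\dots+b_gz^g+b_{g-1}z^{g+1}+\dots+z^{2g}=z^gP_b(z+z^{-1}).
\]
Thus $P_b(2\cos\phi)=2\cos g\phi+\sum_{0<k<g}2b_k\cos(g-k)\phi+b_g$. Let $V$ consist of the $b$ for which $P_b(t)=\prod_j(t-2\cos\theta_j)$ with $0\leq\theta_1\leq\dots\leq\theta_g\leq\pi$. Let $V^\circ$ be the part where all these inequalities are strict. The formula $f(X)=q^gF_b(X/\sqrt q)$ identifies $\W_g$ with $V\cap\Lambda$, where $\Lambda=\prod_{k\leq g}q^{-k/2}\Z$.

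Put $x_\pm=F_b(\pm1)$ and $x=(x_+,x_-)$. Define $\sigma_k$ by $\log F_b(z)=-\sum_k\sigma_kz^k/k$. For $k\leq g$, the sum $\sigma_k+kb_k$ is a polynomial in $b_1,\dots,b_{k-1}$. On $V$ we have $0\leq x_\pm\leq4^g$ and $\sigma_k=2\sum_j\cos k\theta_j$. Hence
\begin{equation}\label{eq:range}
\text{on $V$, given $b_1,\dots,b_{k-1}$, the coordinate $b_k$ lies in an interval of length $4g$.}
\end{equation}
With $r=g^{-4/g}$, define
\[
E(b)=\sum_{k\leq n}r^{2k}\sigma_k^2/k.
\]
This depends only on $b_1,\dots,b_n$. We call $b$ \emph{tame} if $b\in V$ and $E(b)\leq3g^{1.1}$. The first result of this section will allow us to ignore all other points.

\begin{proposition}\label{prop:wild}
Fix $b_1,\dots,b_n$ with $E\geq g^{1.1}$, and let $S$ be the set of $(b_{n+1},\dots,b_g)$ with $b\in V$.
\begin{enumerate}
\item The projection of $S$ to the coordinates $b_{n+1},\dots,b_{g-2}$ has volume $\ee$.
\item The set $S$ contains $\ee\prod_{k>n}q^{k/2}$ points of $\prod_{k>n}q^{-k/2}\Z$.
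\end{enumerate}
\end{proposition}

For the second result, let $\tau=g^{-20}$ and $\gamma\in\{1,1+\tau\}$. The operator
\[
P(t)\longmapsto\operatorname{Re}P\bigl(\gamma t+\ii\tau\sqrt{4-t^2}\bigr)\qquad(|t|\leq2)
\]
sends real polynomials to real polynomials without raising the degree. In degrees up to $g$, Markov's inequality shows that its matrix in the basis $1,2\cos\phi,\dots,2\cos g\phi$ is within $O(g^2\tau)$ of the identity. After multiplication by a constant $\lambda=1+O(g^2\tau)$, it preserves monic polynomials of degree $g$. We obtain a lower triangular affine map of $b$, called $D$ when $\gamma=1+\tau$ and $D'$ when $\gamma=1$. Note that $D'$ multiplies $x$ by its constant $\lambda$.

\begin{proposition}\label{prop:margin}
Let $b$ be tame and $c\in\R^g$.
\begin{enumerate}
\item If $\|c-b\|\leq\delta$, then $Dc\in V^\circ$.
\item If $\|c-b\|<\delta\,x_+(b)x_-(b)$, then $D'c\in V^\circ$.
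\end{enumerate}
\end{proposition}

Both proofs use the following functions attached to $b\in V$:
\begin{gather*}
U(\phi)=-\sum_{k\leq n}\frac{r^k\sigma_k}{k}\cos k\phi,\\
\varpi(\phi)=\frac1{2g}\sum_{j,\pm}\frac{1-r^2}{|1-re^{\ii(\phi\pm\theta_j)}|^2}=1+\frac1g\sum_{k\geq1}r^k\sigma_k\cos k\phi.
\end{gather*}
The second is a probability density for $\dif\phi/\pi$ on $[0,\pi]$, and $\varpi\leq g$. We have $r^{n+1}\leq g^{-2}$, and $|1-rz|^2=(1-r)^2+r|1-z|^2$ for $|z|=1$. Therefore
\begin{equation}\label{eq:FU}
\log|F_b(re^{\ii\phi})|=U(\phi)+O(1),\qquad |P_b(2\cos\phi)|\leq r^{-g}|F_b(re^{\ii\phi})|\ll g^4e^{U(\phi)}.
\end{equation}
For tame $b$, the Cauchy--Schwarz inequality and \eqref{eq:FU} give
\begin{equation}\label{eq:tame}
U\ll g^{0.55}\log g,\qquad\varpi\ll g^{0.55},\qquad x_\pm\leq\delta^{-1},\qquad\sigma_k\ll g^{0.55}\log g\quad(1\leq k\leq3L).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:wild}]
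We may assume that $S$ is nonempty, and take $\varpi$ from one of its points. The function $U$ is the same for all of them. Give polynomials in $t=2\cos\phi$ the norm of $L^2(e^{-2U}\dif\phi/\pi)$, and let $\eta_j$ be the least norm of a monic polynomial of degree $j$. Jensen's inequality gives $\log\eta_j\geq0$. Testing with $2\cos j\phi$, or with $1$ if $j=0$, gives $\log\eta_j\leq3g\log g$.

By \eqref{eq:FU}, the polynomials $P_b$ coming from $S$ differ by polynomials of degree less than $J$ and norm $O(g^4)$. Expand these differences in orthogonal polynomials. It follows that, given the preceding coordinates, $b_{g-j}$ lies in an interval of length $O(g^4/\eta_j)$. Its mesh in $\Lambda$ is at most $e^{-g/6}$. So the volume in (a), and the count in (b) divided by $\prod_{k>n}q^{k/2}$, are at most
\begin{equation}\label{eq:wild}
g^{O(g)}\exp\Bigl(-\sum_{j<J}\min(\log\eta_j,g/6)\Bigr)\leq g^{O(g)}\exp\Bigl(-\frac{1}{18\log g}\sum_{j<J}\log\eta_j\Bigr).
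\end{equation}

Heine's formula for the Gram determinant reads
\[
\prod_{j<J}\eta_j^2=\frac1{J!}\int_{[0,\pi]^J}\prod_{i<j}(t_i-t_j)^2\prod_ie^{-2U(\phi_i)}\frac{\dif\phi_i}{\pi},\qquad t_i=2\cos\phi_i.
\]
Draw the $\phi_i$ independently with density $\varpi$. Then $U(\phi_1)$ has mean $-E/(2g)$. The quantity $\log|t_1-t_2|=-\sum_k\frac2k\cos k\phi_1\cos k\phi_2$ has mean $-(E+O(1))/(2g^2)$. Jensen's inequality now gives
\[
2\sum_{j<J}\log\eta_j\geq\Bigl(\frac Jg-\frac{J^2}{2g^2}\Bigr)E-O(g\log g)\geq\frac38E-O(g\log g).
\]
Hence \eqref{eq:wild} is $\ee$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:margin}]
Write $\Xi$ for any quantity $\exp(O(g^{0.55}\log^2g))$. Fix $\phi\in[0,\pi]$, and put $t=2\cos\phi$, $t_j=2\cos\theta_j$ and $\zeta=\gamma t+2\ii\tau\sin\phi$. The bound on $\varpi$ in \eqref{eq:tame} implies
\begin{equation}\label{eq:near}
\sum_j\min\Bigl(1,\frac{(1-r)^2}{(\theta_j-\phi)^2}\Bigr)\ll g^{0.55}\log g.
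\end{equation}
Call $j$ \emph{near} if $|\theta_j-\phi|\leq1-r$, and \emph{far} otherwise. For far $j$ we have $|t-t_j|\gg g^{-2}$, so $|\zeta-t_j|=(1+O(g^2\tau))|t-t_j|$. Moreover
\[
\prod_\pm|1-re^{\ii(\phi\pm\theta_j)}|\leq|t-t_j|\Bigl(1+O\Bigl(\frac{(1-r)^2}{(\theta_j-\phi)^2}\Bigr)\Bigr).
\]
For near $j$ the left side is at most $4$. So \eqref{eq:FU}, \eqref{eq:tame} and \eqref{eq:near} give $\prod_{\rm far}|\zeta-t_j|\geq\Xi$.

If $\gamma=1+\tau$, then $|\zeta-t_j|\gg\tau^2$ for all $j$, and hence $|P_b(\zeta)|\geq\Xi$. If $\gamma=1$, then $|\zeta-t_j|\gg\tau(4-t_j^2)$. Here $\prod_j(4-t_j^2)=x_+x_-$, while
\[
\prod_{\rm far}(4-t_j^2)\leq\Xi\prod_j\bigl((r+r^{-1})^2-t_j^2\bigr)=\Xi\,r^{-2g}F_b(r)F_b(-r)\leq\Xi.
\]
So in this case $|P_b(\zeta)|\geq\Xi\,x_+x_-$.

As $\phi$ runs from $0$ to $\pi$, the argument of $P_b(\zeta)$ runs from $0$ to $g\pi$; in (b) this uses $x_+x_->0$. So $P_{Db}$ alternates in sign at $g+1$ points of $[-2,2]$, with absolute values at least $\Xi$. The same holds for $P_{D'b}$ with $\Xi\,x_+x_-$. Replacing $b$ by $c$ changes these values by $O(g\|c-b\|)$, which preserves their signs.
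\end{proof}

\section{Lattice point counting}\label{sec:lattice}

In this section we compare sums over $\Lambda$ with integrals over $V$, keeping track of the boundary values $x$. Let $w=(x_+x_-)^{-1/2}$ and $I_\nu=\int_Vw^\nu\dif b$ for $\nu\in\{0,1\}$. Write $v_g=I_0$ for the volume of $V$. The Jacobian from the roots of $P_b$ to $b$ is the Vandermonde determinant. Selberg's integral \cite{Selberg} states that
\[
\int_{[0,1]^g}\prod_j(y_j-y_j^2)^{a-1}\prod_{i<j}|y_i-y_j|\dif y=\prod_{j=0}^{g-1}\frac{\Gamma(a+\frac j2)^2\,\Gamma(\frac{j+3}2)}{\Gamma(2a+\frac{g+j-1}2)\,\Gamma(\frac32)}.
\]
Taking $a=1$ and $a=1/2$ gives (see also \cite{DH} for $v_g$)
\begin{equation}\label{eq:selberg}
\frac{v_g}{v_{g-1}}=\frac{2\cdot4^g}{g\binom{2g}{g}}\sim2\sqrt{\frac\pi g},\qquad
\frac{I_1}{v_g}=\frac{\sqrt\pi\,\Gamma(g+\frac12)}{2^g\,\Gamma(\frac{g+1}2)^2}\longrightarrow\frac1{\sqrt2}.
\end{equation}
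Let $\W_g^*$ be the set of points of $\Lambda$ within distance $\delta/2$ of a tame point.

\begin{proposition}\label{prop:count}
There is a constant $\Theta>0$, depending only on $q$, such that
\[
N_g\sim|\W_g^*|\sim\Theta\,v_g\,q^{g(g+1)/4}.
\]
The number of Weil polynomials that are not tame is $\ee N_g$.
\end{proposition}

We deduce this from a finer statement. A \emph{grid} $\G$ is the image of $\Lambda$ under a lower triangular affine map whose coefficients are within $g^{-10}$ of those of the identity. Let $\G_k$ be its projection to the first $k$ coordinates. Over each point of $\G_{k-1}$, the coordinate $b_k$ runs through a progression with a fixed difference $(1+O(g^{-10}))q^{-k/2}$. Let $\cov\G_k$ be the product of the first $k$ differences.

Fix a smooth function $\chi_0\colon\R\to[0,1]$ that is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put $\chi=\chi_0(E/g^{1.1})$ on $V^\circ$, and $\chi=0$ elsewhere. We use $(b_1,\dots,b_{g-2},x)$ as coordinates, so that $\dif b=\frac14\dif b_1\cdots\dif b_{g-2}\dif x$. Define
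\[
\rho_k=\int\chi\dif b_{k+1}\cdots\dif b_{g-2},\qquad
\rho_{\G,k}(x)=\cov\G_k\sum_{(b_1,\dots,b_k)\in\G_k}\rho_k,\qquad\rho_\G=\rho_{\G,K}.
\]
We also regard $\rho_k$ as a function of $x$ and $\sigma_1,\dots,\sigma_k$.

\begin{proposition}\label{prop:density}
With the same constant $\Theta$, the following hold uniformly over all grids.
\begin{enumerate}
\item If $\log(x'_\pm/x_\pm)\ll g^{-0.6}$, then $\rho_\G(x')=(1+o(1))\rho_\G(x)+\ee$.
\item For $\nu\in\{0,1\}$, we have $\frac14\int\rho_\G\,w^\nu\dif x\sim\Theta I_\nu$.
\end{enumerate}
\end{proposition}

\subsection*{Moving the roots}
The first lemma provides enough freedom to move one coordinate while holding the others still.

\begin{lemma}\label{lem:gram}
Let $b$ be tame and $1\leq k\leq2K$. The matrix $M=(\sum_j\cos l\theta_j\cos m\theta_j)_{0\leq l,m\leq k}$ has least eigenvalue $\gg e^{-k/10}$. If $k\leq L+1$, its least eigenvalue is $\gg g$.
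\end{lemma}
\begin{proof}
The entries are $(\sigma_{|l-m|}+\sigma_{l+m})/4$ with $\sigma_0=2g$, so the second claim follows from \eqref{eq:tame}. For the first, let $\psi$ be a cosine polynomial of degree at most $k$ with $\max|\psi|=1$. It suffices to find some $\theta_j$ in the set $\mathcal O=\{|\psi|>e^{-k/20}\}\subset\R/2\pi\Z$.

A trigonometric polynomial of degree at most $k$ that is bounded by $1$ outside a set of measure $s\leq\pi/2$ is bounded by $e^{4ks}$ everywhere \cite[Theorem~5.1.2]{BE}. So $\mathcal O$ has measure at least $1/80$. It has at most $4k$ boundary points. Removing the points within $1/(2000k)$ of these leaves a set $\mathcal O'$ of measure $\gg1$.

Define $\varpi'$ like $\varpi$, with $r'=1-g^{-0.8}$ in place of $r$. If no $\theta_j$ lies in $\mathcal O$, then $\int_{\mathcal O'}\varpi'\ll k(1-r')=o(1)$. This contradicts the estimate
\[
\int(\varpi'-1)^2\ll g^{-2}\sum_l(r')^{2l}\sigma_l^2\ll g^{-1.2}E+o(1)=o(1).\qedhere
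\]
\end{proof}

For $\sigma=(\sigma_1,\dots,\sigma_L)$, put $\bar\rho(\sigma)=\frac14\int\rho_L\,w^\nu\dif x$. Let $m_k=2\nu-1$ for even $k$, and $m_k=0$ for odd $k$.

\begin{lemma}\label{lem:deriv}
We have
\begin{enumerate}
\item $|\partial\rho_k/\partial\sigma_k|\leq g^{O(1)}e^{k/5}\rho_k+\ee$ for $k\leq K$;
\item $|\partial\rho_L/\partial\log x_\pm|\leq g^{0.56}\rho_L+\ee$;
\item $\partial\bar\rho/\partial\sigma_k=-\bigl(\frac{\sigma_k-m_k}{2k}+O(g^{-0.4}(1+\|\sigma\|))\bigr)\bar\rho+\ee$ for $k\leq L$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the coordinates $\theta_j$ on $V^\circ$, the measure $w^\nu\dif b$ has density proportional to
\[
\prod_{i<j}|\cos\theta_i-\cos\theta_j|\prod_j\sin^{1-\nu}\theta_j.
\]
Let $\vv_l=\sum_j\sin(l\theta_j)\,\partial/\partial\theta_j$. Sum the identity
\[
\frac{\sin l\theta'\sin\theta'-\sin l\theta\sin\theta}{\cos\theta-\cos\theta'}=\cos l\theta+\cos l\theta'+2\sum_{0<i<l}\cos i\theta\cos(l-i)\theta'
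\]
over all pairs of roots. This shows that the divergence of $\vv_l$ for our measure is
\begin{equation}\label{eq:div}
\dv\vv_l=\frac g2\sigma_l+\frac14\sum_{0<i<l}\sigma_i\sigma_{l-i}+\frac l4\sigma_l+\Bigl(\frac12-\nu\Bigr)\sum_j\sin l\theta_j\cot\theta_j.
\end{equation}
The last term is $-gm_l/2+O(l\max_{1\leq i\leq l}|\sigma_i|)$.

Let $\xi$ be either $(\log x_+,\log x_-,\sigma_1,\dots,\sigma_k)$ or $(\sigma_1,\dots,\sigma_L)$. Suppose that $\vv=\sum_lc_l\vv_l$ has coefficients $c_l(\theta)$ that are smooth near the tame set, and that $\vv\xi$ is a constant coordinate vector. The field $\vv$ is tangent to all faces of the simplex $0\leq\theta_1\leq\dots\leq\theta_g\leq\pi$. Near the support of $\chi$, its flow therefore exists for a short time, preserves $V^\circ$, and maps fibres of $\xi$ to fibres.

These fibres have finite measure. By the change of variables formula, the corresponding partial derivative of the fibre integral of $\chi$ is the fibre integral of
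\[
\chi\dv\vv+\vv\chi,\qquad\text{where}\quad\dv\vv=\sum_l(c_l\dv\vv_l+\vv_lc_l).
\]
In each case below, $\vv\chi$ is at most $e^{O(g)}$ and is supported where $E\geq g^{1.1}$. By Proposition~\ref{prop:wild}(a) and \eqref{eq:range}, it contributes $\ee$. It remains to construct $\vv$ and estimate $\dv\vv$ on tame points.

For (a) and (b), take $\nu=0$ and the first choice of $\xi$. The fibre integral of $\chi$ is then a constant multiple of $x_+x_-\rho_k$. Try $\vv=\sum_j\psi(\theta_j)\sin\theta_j\,\partial/\partial\theta_j$, with $\psi$ a cosine polynomial of degree at most $k+1$. The components of $\vv\xi$ are the sums $\sum_j\psi(\theta_j)u(\theta_j)$, where $u$ runs through
\[
1+\cos\theta,\qquad-1+\cos\theta,\qquad l\bigl(\cos(l+1)\theta-\cos(l-1)\theta\bigr)\quad(1\leq l\leq k).
\]
Prescribing $\vv\xi$ thus means prescribing constant values $O(1)$ for $\sum_j\psi(\theta_j)\cos m\theta_j$, where $0\leq m\leq k+1$. We solve for $\psi$ by inverting the matrix $M$ of Lemma~\ref{lem:gram}. Let $\mu$ be its least eigenvalue. The entries of $\vv_lM$ are $O(kg)$, so
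\[
c_l\ll k^{O(1)}\mu^{-1},\qquad\vv_lc_l\ll k^{O(1)}g\mu^{-2}.
\]
This proves (a). For $k=L$, we use \eqref{eq:tame} and \eqref{eq:div} to get $\dv\vv\ll g^{0.55}L^{O(1)}$, which proves (b).

For (c), take the second choice of $\xi$. For $k,l\leq L$ we have
\[
\vv_k\sigma_l=-\tfrac l2(\sigma_{|k-l|}-\sigma_{k+l})=-lg\bigl(\mathbf 1_{k=l}+O(g^{-0.44})\bigr).
\]
Inverting this matrix gives a field $\vv=-(kg)^{-1}(\vv_k+\sum_{l\leq L}O(g^{-0.43})\vv_l)$ over $\partial/\partial\sigma_k$, with $\vv_lc_l\ll L^{O(1)}/g$. By \eqref{eq:tame} and \eqref{eq:div}, we have $\dv\vv_l=\frac g2(\sigma_l-m_l+O(g^{-0.43}\|\sigma\|))$. Part (c) follows.
\end{proof}

\subsection*{From sums to integrals}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
The error in a Riemann sum is at most the mesh times the total variation. Apply this to the sum over $b_k$. For $L<k\leq K$, Lemma~\ref{lem:deriv}(a) and \eqref{eq:range} give
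\[
|\rho_{\G,k}-\rho_{\G,k-1}|\leq g^{O(1)}e^{k/5}q^{-k/2}\rho_{\G,k-1}+\ee\leq g^{-2}\rho_{\G,k-1}+\ee.
\]
So $\rho_\G=(1+o(1))\rho_{\G,L}+\ee$. Part (a) now follows from Lemma~\ref{lem:deriv}(b).

For (b), put $Q=\sum_{k\leq L}(\sigma_k-m_k)^2/(4k)$. The function $\bar\rho$ vanishes outside the cube $\|\sigma\|\leq2g$. For $\sigma$ in the cube, follow the segment $m+s(\sigma-m)$ with $0\leq s\leq1$. Along it, Lemma~\ref{lem:deriv}(c) reads $\dif\bar\rho/\dif s=a(s)\bar\rho+\ee$, where
\[
a(s)=-2sQ+O\bigl(g^{-1/3}(\sqrt Q+sQ)\bigr).
\]
Since $\int_s^1a\leq1$ for all $s$, integration gives
\[
\bar\rho(\sigma)=\bar\rho(m)\exp\bigl(-Q+O(g^{-1/3}(1+Q))\bigr)+\ee.
\]
We know that $\int\bar\rho\dif b_1\cdots\dif b_L=I_\nu+\ee$. For $\beta=1+O(g^{-1/3})$, the integrals of $e^{-\beta Q}$ are all asymptotically equal. It therefore suffices to prove that
\begin{equation}\label{eq:theta}
\cov\G_L\sum_{\G_L}e^{-\beta Q}\Big/\int e^{-\beta Q}\dif b_1\cdots\dif b_L\longrightarrow\Theta.
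\end{equation}
(Outside the cube we have $Q>g$, so that part is negligible in both the sum and the integral.)

Sum over $b_L,b_{L-1},\dots$ in turn. At each stage $\sigma_k$ runs through a progression with difference $\sim kq^{-k/2}$. By Poisson summation, replacing this sum by an integral costs a factor between $1-\exp(-q^k/k)$ and $1+\exp(-q^k/k)$. So, up to an arbitrarily small error, we may replace $L$ in \eqref{eq:theta} by a fixed $l$. For fixed $l$, the set $\G_l$ tends to $\Lambda_l$ and the Gaussian tails are uniformly small. Hence the quotient in \eqref{eq:theta} has a positive limit that does not depend on the grids.

Finally, inverting the power series $F_b$ modulo $z^{l+1}$ permutes $\Lambda_l$ and negates $\sigma_1,\dots,\sigma_l$. Changing $\nu$ negates $m$. So the limit does not depend on $\nu$ either.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Let $\mu_\G$ be $\cov\G_K$ times the product of counting measure on $\G_K$ and Lebesgue measure on $\R^{g-K}$. By Propositions~\ref{prop:wild}(a) and~\ref{prop:density}(b), both $V^\circ$ and its tame part have $\mu_\G$-measure $\sim\Theta v_g$. The map $D$ carries $\mu_\G$ to $(1+o(1))\mu_{D\G}$. Put $Y=\{0\}^K\times\prod_{k>K}[0,q^{-k/2})$. The sets $b+Y$ with $b\in\Lambda$ are disjoint. They have diameter $o(\delta)$ and $\mu_\Lambda$-measure $q^{-g(g+1)/4}$.

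If $b\in\W_g^*$, then $D(b+Y)\subset V^\circ$ by Proposition~\ref{prop:margin}(a). This bounds $|\W_g^*|$ from above as claimed. Conversely, let $c$ be tame with $(c_1,\dots,c_K)\in(D^{-1}\Lambda)_K$. Then $Dc\in b+Y$ for some $b\in\Lambda$. As $\|D^{-1}b-c\|\leq\delta$, the same proposition gives $b\in V^\circ$. This bounds $N_g$ from below as claimed.

By Proposition~\ref{prop:wild}(b) and \eqref{eq:range}, only $\ee\,q^{g(g+1)/4}$ Weil polynomials are not tame. All the others lie in $\W_g^*$, so the two bounds match.
\end{proof}

\section{The square discriminants}\label{sec:square}

Write $h\equiv A+BT\bmod(T^2-4q)$ with $A,B\in\Z$, and put
\[
R=h(2\sqrt q)h(-2\sqrt q)=\prod_j(\beta_j^2-4q)=A^2-4qB^2.
\]
By \cite[\S2]{AO}, we have
\begin{equation}\label{eq:disc}
\Delta(f)=q^{g(g-1)}R\,\Delta(h)^2.
\end{equation}
In this section $g$ is even, so that $x_\pm=(A\pm2\sqrt qB)/H$. Set $\kappa=\frac3{\pi^2}\bigl(1+e\frac{p-1}{p+1}\bigr)$.

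\begin{proposition}\label{prop:square}
For even $g$, the number of $f\in\W_g$ for which $R$ is a nonzero square is
\[
\sim\frac{\kappa}{\sqrt2}\,\frac{\log H}{H}\,N_g.
\]
\end{proposition}

Call $x\in\R_{>0}^2$ a \emph{conic point} if it comes from integers $A$ and $B$ with $A^2-4qB^2$ a square. Use the coordinates $\xi=\frac12\log(x_+x_-)$ and $\zeta=\frac12\log(x_+/x_-)$. Divide the $(\xi,\zeta)$-plane into square \emph{cells} of side $\epsilon=g^{-0.6}$.

\begin{lemma}\label{lem:conic}
\begin{enumerate}
\item Uniformly over cells $\mathcal C$ on which $\xi,\zeta\ll g^{0.57}$, the number of conic points in $\mathcal C$ is
\[
\sim\frac{\kappa H\log H}{4\sqrt q}\int_{\mathcal C}w\dif x.
\]
\item There are $O(g^3\delta^6H)$ conic points with $x_\pm\leq\delta^{-1}$ and $x_+x_-\leq\delta^{12}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $A^2-4qB^2=C^2$ with $A,C>0$. Then $(A\pm C)/2$ are integers with product $qB^2$. Write $2B/(A+C)=t/s$ in lowest terms, with $s>0$. We obtain the bijective parametrisation
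\[
A=k(s^2+qt^2),\qquad B=kst,\qquad C=kQ,\qquad Q=s^2-qt^2\geq1.
\]
Here $k$ is a positive multiple of $1/d$, where $d=\gcd(s^2,st,qt^2)=\gcd(s,q)$. In these terms $e^\xi=kQ/H$ and $e^\zeta=(s+\sqrt qt)/(s-\sqrt qt)$.

Restricting $\zeta$ to an interval of length $\epsilon$ restricts $(s,t)$ to a sector. The part of the sector with $Q\leq y$ has area $\epsilon y/(4\sqrt q)$. Let $S(y)$ be the sum of $d$ over the primitive points in this part. These points lie in a triangle of area $O(\epsilon y)$ with a vertex at the origin. Consecutive ones span a triangle of area at least $1/2$ with the origin. So
\begin{equation}\label{eq:S}
S(y)\ll1+\epsilon y
\end{equation}
for every sector.

Among primitive points, the condition $p^j\mid s$ has density $p^{1-j}/(p+1)$ for $j\geq1$. So $d$ has mean $1+e(p-1)/(p+1)$. In (a), the region has perimeter at most $\delta^{-O(1)}\sqrt y$. M\"obius inversion therefore gives $S(y)\sim\kappa\epsilon y/(2\sqrt q)$, uniformly for $y\geq\exp(g^{0.7})$.

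Let $\xi$ now denote the least value of that coordinate on $\mathcal C$. Only pairs $(s,t)$ with $Q\leq y_0=2qHe^\xi$ contribute, and each gives $dHe^\xi(e^\epsilon-1)/Q+O(1)$ values of $k$. By partial summation,
\[
\sum_{Q\leq y_0}\frac dQ=(1+o(1))\frac{\kappa\epsilon}{2\sqrt q}\log H+O(1+\epsilon g^{0.7}).
\]
The main term has order $g^{0.4}$, so it dominates. The errors $O(1)$ add up to $O(\epsilon He^\xi)$. The count is thus $\sim\kappa\epsilon^2e^\xi H\log H/(2\sqrt q)$. Since $w\dif x=2e^\xi\dif\xi\dif\zeta$, this proves (a).

In (b), the inequality $C\geq1$ forces $\zeta\ll g$, which leaves $O(g^2)$ sectors. By \eqref{eq:S}, each contributes at most $\delta^6H\sum_{Q\leq qH}d/Q\ll g\delta^6H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
For a conic point $x$, let $N(x)$ be the number of Weil polynomials with boundary values $x$. Let $N'(x)$ count the tame ones. The sums of $N$ and $N'$ differ by $\ee N_g$. Given $(b_1,\dots,b_{g-2})\in\Lambda_{g-2}$, each $(A,B)\in\Z^2$ comes from exactly one point of $\Lambda$.

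Suppose that $x_+x_-\geq\delta^{12}/2$. We repeat the proof of Proposition~\ref{prop:count} inside the slice with boundary values $x$, using $D'$ instead of $D$. Moving $b_{K+1},\dots,b_{g-2}$ by at most their mesh, with $x$ fixed, moves $b$ by $O(gq^{-K/2})=o(\delta^{13})$. So Proposition~\ref{prop:margin}(b) applies. As $D'$ multiplies $x$ by $\lambda$, we obtain
\begin{equation}\label{eq:sandwich}
\begin{aligned}
N'(x)\cov\Lambda_{g-2}&\leq(1+o(1))\rho_{D'\Lambda}(\lambda x)+\ee,\\
N(x)\cov\Lambda_{g-2}&\geq(1-o(1))\rho_{(D')^{-1}\Lambda}(x/\lambda).
\end{aligned}
\end{equation}
By Proposition~\ref{prop:density}(a), both right sides may be evaluated at any point of the cell of $x$ instead, at the cost of a factor $1+o(1)$ and a term $\ee$.

Next we show that the range $x_+x_-\leq\delta^{12}$ does not matter. Recall that $x_\pm\leq\delta^{-1}$ on tame points. Varying the last two coordinates inside $\W_g^*$ gives $N'(x)\ll\delta^{-2}H^{-2}N_g$. By Lemma~\ref{lem:conic}(b), this range contributes $o(N_g/H)$ to the sum of $N'$. Likewise, both grids in \eqref{eq:sandwich} satisfy $\delta^2\rho_\G(x)\ll\mu_\G(D^{-1}V^\circ)\ll v_g$ by Proposition~\ref{prop:margin}(a). In our range $w\leq\delta^3(x_+x_-)^{-3/4}$, so it contributes $O(\delta^{1/2}v_g)$ to $\int\rho_\G\,w\dif x$.

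Now sum \eqref{eq:sandwich} over the cells that meet $\{x_\pm\leq\delta^{-1},\ x_+x_-\geq\delta^{12}\}$. By Lemma~\ref{lem:conic}(a) and Proposition~\ref{prop:density}(b), the upper and lower bounds for our count are both asymptotic to
\[
\frac{\kappa H\log H}{\sqrt q\,\cov\Lambda_{g-2}}\,\Theta I_1=\frac{\kappa\log H}{H}\,\Theta I_1\,q^{g(g+1)/4}.
\]
We conclude with \eqref{eq:selberg} and Proposition~\ref{prop:count}.
\end{proof}

\section{The remaining groups}\label{sec:other}

The aim of this section is the following bound.

\begin{proposition}\label{prop:other}
There are $O(q^{-g}N_g)$ irreducible $f\in\W_g$ for which $G_f$ is neither $C_2\wr S_g$ nor $(C_2\wr S_g)\cap A_{2g}$.
\end{proposition}

For $g\geq3$, the polynomial $f$ is irreducible if and only if $h$ is. In that case $f$ has no real roots. So complex conjugation is the element $(-1,\dots,-1)$ of the kernel $G_f\cap C_2^g$ of the map $G_f\to G_h$.

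\subsection*{Subfields}

\begin{lemma}\label{lem:subfield}
There are at most $q^{(3/16+o(1))g^2}$ irreducible $f\in\W_g$ for which $G_h$ is imprimitive, or for which $G_h=S_g$ and $|G_f\cap C_2^g|=2$.
\end{lemma}
\begin{proof}
Let $c\geq1$. At most $\prod_{j\leq d}(4dc^j+1)$ monic integer polynomials of degree $d$ have all their roots in a given interval of length $4c$. Indeed, the monic Chebyshev polynomial of degree $j$ is bounded by $2c^j$ on that interval. Summing it over the roots confines the $j$-th coefficient to an interval of length $4dc^j$, given the earlier ones.

Suppose that $G_h$ is imprimitive. Let $z$ be a root of $f$ and $\beta=z+\bar z$. Let $\mathbf K\neq\Q$ be a minimal subfield of $\Q(\beta)$, of degree $d$, and write $g=dm$. Then $d,m\geq2$. The trace $y_j$ of $z^j+\bar z^j$ from $\Q(\beta)$ to $\mathbf K$ is an algebraic integer with all conjugates in $[-2mq^{j/2},2mq^{j/2}]$. The elements $y_1,\dots,y_m$ determine $h$. Distinct integers of $\mathbf K$ differ by at least $1$ in some embedding. So each $\mathbf K$ accounts for at most
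\[
\prod_{j\leq m}(4mq^{j/2}+1)^d\leq g^{O(g)}q^{g^2/(4d)}
\]
polynomials.

Some $y_j$ with $j\leq m$ is irrational, and then it generates $\mathbf K$. For $m\geq3$, we count its possible minimal polynomials with $c=mq^{m/2}$. For $m=2$ and $y_1\notin\Q$, we take $c=2\sqrt q$. For $m=2$ and $y_1\in\Z$, there are $O(1)$ choices of $y_1$. The relative norm of $\beta$ then generates $\mathbf K$ and has its conjugates in $[y_1^2/4-4q,y_1^2/4]$, so we take $c=q$. In all cases $\log_qc\leq\min(3m^2/8,2m)$. Hence there are at most $g^{O(g)}q^{\min(3g^2/16,\,gd)}$ fields $\mathbf K$. Treating $d\leq\sqrt g$ and $d>\sqrt g$ separately gives the stated bound.

Now suppose that $G_h=S_g$ and that the kernel has order $2$. Let $G'$ be the preimage of $A_g$, and label the roots of $f$ as $z_i,\bar z_i$. The subgroup of $G'$ fixing $z_i$ and $\{z_j,\bar z_j\}$ is isomorphic to $A_{g-2}$. This group is perfect, so it fixes $z_j$. Thus $G'$ has two orbits on ordered pairs of roots with distinct indices, and $(z_i,z_j)$ and $(z_i,\bar z_j)$ lie in different ones.

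Choose an orbit. Put $\epsilon_{ij}=1$ if it contains $(z_i,z_j)$, and $\epsilon_{ij}=-1$ otherwise. For distinct indices, the product $\epsilon_{ij}\epsilon_{jk}\epsilon_{ik}$ is unchanged when a root is swapped with its conjugate. So it is constant, as $A_g$ is $3$-transitive. It equals $1$ for exactly one of the two orbits, which $G_f$ must then preserve. For this orbit we can relabel so that all $\epsilon_{ij}=1$. Then $\{z_1,\dots,z_g\}$ is a block for $G_f$, and $f=f_1\bar f_1$ over an imaginary quadratic field.

That field is generated by a coefficient of $f_1$, which leaves $e^{O(g)}$ choices for it. Since $\bar z_i=q/z_i$, the polynomial $f_1$ is determined by its constant term and its first $n$ power sums. This gives at most $g^{O(g)}\prod_{j\leq n}q^j\leq g^{O(g)}q^{g^2/8}$ polynomials.
\end{proof}

\subsection*{A sieve}
Set $s=30$, $\alpha=10^{-12}$ and $k_0=\lfloor6\alpha g\rfloor$. Let $\mathcal P$ be the set of primes in $(q^{\alpha g},2q^{\alpha g}]$. For a real function $\varphi$ on the monic polynomials of degree $g$ over $\FF_\ell$, define
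\[
\mathcal N(\varphi)=\max_h\ \EE\prod_{\omega\in\{0,1\}^s}\varphi(h+u_0+\omega_1u_1+\dots+\omega_su_s).
\]
Here the $u_i\in\FF_\ell[T]$ are independent and uniform, subject to $\deg u_0<g-k_0$ and $\deg u_i<J$ for $i\geq1$.

\begin{lemma}\label{lem:sieve}
For each $\ell\in\mathcal P$, suppose that $|\varphi_\ell|\leq1$ and $\mathcal N(\varphi_\ell)\leq\ell^{-\sqrt g}$. Put $\Phi(h)=|\mathcal P|^{-1}\sum_\ell\varphi_\ell(h)$. Then there are $O((0.8/q)^gN_g)$ Weil polynomials with $\Phi(h)\geq g^{-2}$.
\end{lemma}
\begin{proof}
Use the integer coordinates $a_k=q^{k/2}b_k$. Increasing $a_k$ by $1$ adds to $h$ a fixed monic integer polynomial of degree $g-k$. Tile $\Z^g$ by boxes with sides
\[
S_k=1\quad(k\leq k_0),\qquad S_k=\lfloor q^{2\alpha g}\rfloor\quad(k_0<k\leq n),\qquad S_k=\lfloor q^{0.24g}\rfloor\quad(k>n).
\]
A box that contains a tame point lies in $\W_g^*$. By Proposition~\ref{prop:count}, it suffices to show that $\Phi\geq g^{-2}$ on a proportion $O((0.8/q)^g)$ of each box.

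Fix a box with centre $a^0$, and vary only the $a_k$ with $k>k_0$. The weight
\[
W(a)=\prod_{k>k_0}\frac{\pi^2}4\Bigl(\frac{\sin(\pi(a_k-a_k^0)/S_k)}{\pi(a_k-a_k^0)/S_k}\Bigr)^2
\]
is at least $1$ on the box, and $\|W\|_1\leq3^g\prod_kS_k$. Its Fourier transform is supported in $\prod_k[-1/S_k,1/S_k]$. Expand $\sum W\Phi^{6/\alpha}$ as an average over tuples of $6/\alpha$ primes. The tuples in which no prime occurs exactly once form a proportion $\ll|\mathcal P|^{-3/\alpha}\leq g^{O(1)}q^{-3g}$.

Consider a tuple in which $\ell$ occurs exactly once. Divide its other entries into $s$ groups of size at most $1/(5\alpha)$, with products $Q_i\ll q^{g/5}$. The corresponding term is $\sum W\Psi$, where $\Psi=\varphi_\ell\Psi_1\cdots\Psi_s$. Here $\Psi_i$ has period $Q_i$ and $|\Psi_i|\leq1$. Let $y=y_0+\sum_iQ_iy_i$, where the following coordinates are independent and uniform in $\{0,\dots,\ell-1\}$: those of $y_0$ with $k>k_0$, and those of $y_1,\dots,y_s$ with $k>n$. All other coordinates are zero.

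The factor $\Psi_i(a+y)$ does not depend on $y_i$, and $Q_i$ is invertible modulo $\ell$. Applying the Cauchy--Schwarz inequality once for each $i$ removes all these factors. For every $a$, we get
\[
|\EE\,\Psi(a+y)|^{2^s}\leq\mathcal N(\varphi_\ell),\qquad\text{hence}\qquad|\EE\,\Psi(a+y)|\leq q^{-3g}.
\]

The $k$-th coordinate of $y$ is $O(q^{-\alpha g}S_k)$. Consider the space of summable functions whose Fourier transform is supported in $\prod_k[-1/S_k,1/S_k]$. By Bernstein's inequality in each variable, translation by $y$ differs from the identity by an operator of norm $o(1)$ on this space. So convolution with the law of $y$ is invertible on it, and $W$ is the convolution of this law with some $W'$ satisfying $\|W'\|_1\leq2\|W\|_1$. It follows that $|\sum W\Psi|\leq2q^{-3g}\|W\|_1$.

Since $6/\alpha$ is even, the required proportion is at most $g^{O(1)}3^gq^{-3g}\ll(0.8/q)^g$.
\end{proof}

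\subsection*{A character sum}

\begin{lemma}\label{lem:character}
For $\ell\in\mathcal P$, each of the Legendre symbols $\varphi(h)=\bigl(\frac{\Delta(h)}\ell\bigr)$ and $\varphi(h)=\bigl(\frac{R\Delta(h)}\ell\bigr)$ satisfies $\mathcal N(\varphi)\leq\ell^{-\sqrt g}$.
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the vector space of tuples $(h,u_1,\dots,u_s)$ with $\deg h\leq g$ and $\deg u_i<J$. View $h_\omega=h+\sum_i\omega_iu_i$ as a binary form of degree $g$, and put $\Pi=\prod_\omega\Delta(h_\omega)$. With $m=\lfloor g/(6\cdot2^s)\rfloor$, we claim that
\begin{equation}\label{eq:full}
\Bigl|\EE_{\mathcal V(\FF_\ell)}\Bigl(\frac\Pi\ell\Bigr)\Bigr|\leq\ell^{-m/4}.
\end{equation}

This implies the lemma. Indeed, the expectation in \eqref{eq:full} is an average of $2^s$-th powers of Gowers $U^s$ norms, taken over cosets of the space of polynomials of degree less than $J$. These terms are nonnegative, so fixing the top $k_0+1$ coefficients of $h$ costs a factor at most $\ell^{k_0+1}$. The symbol $(R/\ell)$ depends only on $(A,B)$, so it is a sum of $\ell^2$ additive characters with coefficients bounded by $1$. Multiplication by a character preserves the $U^s$ norm, so the twist costs a factor $\ell^{O(1)}$. As $m/4\geq2k_0$, both bounds follow.

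To prove \eqref{eq:full}, work over $\overline\FF_\ell$ with $2$-adic cohomology. Let $\PP=\PP(\mathcal V)$ have dimension $d$, and let $j\colon\mathcal U\to\PP$ be the inclusion of $\{\Pi\neq0\}$. As $\Pi$ has even degree, $\sqrt\Pi$ defines a self-dual rank one sheaf $\mathcal L$ on $\mathcal U$. Put $\mathcal K=Rj_*\mathcal L[d]$. Choose distinct $t_1,\dots,t_m\in\overline\FF_\ell$. Let $Z\subset\PP$ be the linear subspace of codimension $2m$ on which $\prod_i(T-t_i)^2$ divides $h$.

\emph{Step 1: the support of $\mathcal K|_Z$ has dimension at most $d-3m$.} We exclude two subsets of $Z$. The first is where $h''(t_i)\prod_{\omega\neq0}h_\omega(t_i)=0$ for all $i$. It has codimension $m$ in $Z$, because the linear forms $h''(t_i)$ and $u_k(t_i)$ are independent on $Z$. The second is where some $h_\omega$ is zero, or has multiple roots in $\PP^1$ of total multiplicity greater than $6m$. A nonzero form of this kind has at most $g-3m$ distinct roots, so this subset has codimension at least $3m$ in $\PP$.

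Let $z$ be any other point of $Z$. We show that $\mathcal K_z=0$. By smooth base change, we may work at a lift of $z$ to $\mathcal V$. There is $t=t_i$ at which $h$ has a root of order exactly $2$ and no other $h_\omega$ vanishes. Over an \'etale neighbourhood of $z$, Hensel's lemma gives a monic quadratic factor $k$ of $h$ lifting $(T-t)^2$. It also gives a unique factor $e_\omega$ of each $h_\omega$, with $e_\omega(t)=1$, lifting the product of all its remaining multiple roots. Up to a unit,
\[
\Pi=\Delta(k)\prod_\omega\Delta(e_\omega).
\]

The product $e_*=\prod_\omega e_\omega$ has degree at most $6m\cdot2^s\leq g$, and $e_*(t)=1$. So the derivative of $\Delta(k)=k'(t)^2-4k(t)$ at $z$ along $h\mapsto h+ye_*$ is nonzero. Hence $\mathcal S=\{\Delta(k)=0\}$ is smooth at $z$, and the map
\[
\mathcal S\times\mathbf A^1\to\mathcal V,\qquad((h,u),y)\mapsto(h+ye_*,u)
\]
is \'etale at $(z,0)$. As $e_\omega$ divides $h_\omega+ye_*$, uniqueness shows that the pullback of $e_\omega$ does not depend on $y$. Replace the coordinate $y$ by $y'=\Delta(k)$. Then $\Pi$ is a unit times $y'$ times a function on $\mathcal S$. So $\mathcal L$ is \'etale locally an external product, one factor being the Kummer sheaf of $\sqrt{y'}$. The derived direct image of that factor has zero stalk at $y'=0$. The K\"unneth formula \cite[4.2.7]{BBD} gives $\mathcal K_z=0$.

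\emph{Step 2: $H^i(\mathcal U,\mathcal L)=0$ for $i<m$.} We use three facts from \cite[\S4.1]{BBD}. First, $\mathcal K$ is perverse, since $j$ is an affine open immersion. Second, a complex in ${}^pD^{\geq a}$ on an affine variety has $H^i_c=0$ for $i<a$. Third, restriction to a hyperplane sends ${}^pD^{\geq a}$ to ${}^pD^{\geq a-1}$.

Cut $\PP$ down to $Z$ one hyperplane at a time. We find that $\mathcal K|_Z\in{}^pD^{\geq-2m}$, and that $H^i(\PP,\mathcal K)\to H^i(Z,\mathcal K)$ is injective for $i\leq-2m$. By Step 1, the ordinary cohomology sheaves of $\mathcal K|_Z$ lie in degrees at least $-2m-(d-3m)=m-d$. So $H^i(\PP,\mathcal K)=0$ for $i<m-d$, as required.

\emph{Step 3: the trace formula.} By Poincar\'e duality, $H^i_c(\mathcal U,\mathcal L)=0$ for $i>2d-m$. The Frobenius eigenvalues on $H_c^i$ have absolute value at most $\ell^{i/2}$ \cite{Deligne}. So the left side of \eqref{eq:full} is at most $\ell^{-m/2}\sum_i\dim H^i_c(\mathcal U,\mathcal L)$.

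The hypersurface $\{\Pi=1\}\subset\mathcal V$ is a finite \'etale cover of $\mathcal U$ that trivialises $\mathcal L$. By Katz \cite{Katz}, the sum of its compactly supported Betti numbers is at most $12(\deg\Pi+3)^{d+2}=g^{O(g)}$. This bounds the sum above. It is less than $\ell^{m/4}$ because $\ell>q^{\alpha g}$, and \eqref{eq:full} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:other}]
Since $N_g=q^{(1+o(1))g^2/4}$, we may discard the polynomials in Lemma~\ref{lem:subfield}. In particular, $G_h$ is primitive.

Suppose that $G_h$ does not contain $A_g$. Then $|G_h|<50g^{\sqrt g}$ by Mar\'oti \cite{Maroti}, so some prime $d\in[g^{2/3},2g^{2/3}]$ does not divide $|G_h|$. Residue degrees in the splitting field divide $|G_h|$. Hence $h$ has no irreducible factor of degree $d$ modulo any prime. Put
\[
\varphi_\ell(h)=\frac1g\sum_I\bigl(\ell^{-d}-\mathbf 1_{I\mid h}\bigr),
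\]
where $I$ runs over the monic irreducibles of degree $d$ in $\FF_\ell[T]$. Then $|\varphi_\ell|\leq1$, and our $h$ satisfies $\varphi_\ell(h)\geq1/(2dg)\geq g^{-2}$ for all $\ell\in\mathcal P$.

Expand the product that defines $\mathcal N(\varphi_\ell)$. As $2^sd\leq J$, the residues of the $u_i$ modulo the distinct $I$ in any one term are independent and uniform. If some $I$ occurs for just one $\omega$, the term vanishes. An $I$ that occurs for at least two $\omega$ contributes a factor at most $4\ell^{-2d}$ in absolute value, since the arguments of $\varphi_\ell$ are pairwise independent modulo $I$. Summing over the $I$ gives $\mathcal N(\varphi_\ell)\ll\ell^{-d}$. So Lemma~\ref{lem:sieve} applies for each $d$, and this case contributes $O(q^{-g}N_g)$.

Suppose next that $\Delta(h)$ or $R\Delta(h)$ is a square. These integers are nonzero and have $g^{O(1)}$ prime factors. So the corresponding Legendre symbol has average at least $1/2$ over $\mathcal P$. By Lemmas~\ref{lem:sieve} and~\ref{lem:character}, this case also contributes $O(q^{-g}N_g)$.

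In all remaining cases, $G_h=S_g$ and $G_f\cap C_2^g$ is an $S_g$-submodule with more than two elements. It is therefore $C_2^g$ or the submodule of even weight, and $G_f$ has index at most $2$. The three subgroups of index $2$ in $C_2\wr S_g$ are those fixing $\sqrt{\Delta(h)}$, $\sqrt{R\Delta(h)}$ and $\sqrt R$. The first two have been excluded. By \eqref{eq:disc}, the third is $(C_2\wr S_g)\cap A_{2g}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Part (c) is Proposition~\ref{prop:other}. We prove (a) and (b); the formula for non-generic $f$ then follows by adding the three parts.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Proposition~\ref{prop:count}, we have $N_d\asymp v_dq^{d(d+1)/4}$ for all $d\geq1$. By \eqref{eq:selberg}, the $v_d$ are bounded and $v_{d-1}/v_d\leq d$. The proportion of $h$ with a factor of degree between $2$ and $g/2$ is therefore at most
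\[
\sum_{2\leq d\leq g/2}\frac{N_dN_{g-d}}{N_g}\ll\sum_{2\leq d\leq g/2}g^dq^{-d(g-d)/2}\ll g^2q^{-g}.
\]
There are $2\lfloor2\sqrt q\rfloor+1$ possible integer roots of $h$. Each occurs for $N_{g-1}$ polynomials, and each pair occurs for $N_{g-2}$. Finally,
\[
\frac{N_{g-1}}{N_g}\sim\frac{v_{g-1}}{v_g}\,q^{-g/2}\sim\frac{\sqrt g}{2\sqrt\pi}\,q^{-g/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $f$ be irreducible. By \eqref{eq:disc}, we have $G_f\leq A_{2g}$ if and only if $R$ is a square. The sign of $R$ is $(-1)^g$, so this never happens for odd $g$. For even $g$, Proposition~\ref{prop:square} shows that $R$ is a nonzero square with probability
\[
\sim\frac{\kappa\log H}{\sqrt2\,H}=c_q\,g\,q^{-g/2}.
\]
By (a) and (c), reducible polynomials and smaller groups account for only $O(\sqrt g\,q^{-g/2})$ of this probability.
\end{proof}

\section{Proof and discussion of Theorem~\ref{thm:isogeny}}\label{sec:isogeny}

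\begin{proof}[Proof of Theorem~\ref{thm:isogeny}]
By Honda--Tate theory, the isogeny classes of dimension $g$ inject into $\W_g$. The image contains every $f$ whose middle coefficient $a_g$ is prime to $p$, and it is all of $\W_g$ when $q=p$; see \cite{DH, Waterhouse}. This proves the last assertion.

On each line in the direction of $a_g$, the set $\W_g^*$ is a union of runs of at least $\delta H-1$ consecutive lattice points. So $p\nmid a_g$ for a proportion $1-1/p+o(1)$ of $\W_g^*$. By Proposition~\ref{prop:count}, the same holds for $\W_g$. There are thus $\gg N_g$ isogeny classes, and Theorem~\ref{thm:main} shows that a proportion $O(gq^{-g/2})$ of them is not generic.

Let $f$ be generic, with roots $z_j,\bar z_j$. The multiplicative relations modulo torsion among the $z_j/\bar z_j$ span a subrepresentation of the irreducible representation $\Q^g$ of $C_2\wr S_g$. This is not all of $\Q^g$, since $G_f$ would then be abelian. So there are no relations, which means that the angle rank is $g$. In particular, every power $z_1^k$ with $k\geq1$ has degree $2g$, and the class is absolutely simple.
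\end{proof}

When $q$ is not prime, some Weil polynomials do not come from abelian varieties of dimension $g$. In that case we have only proved an upper bound for the proportion of exceptional isogeny classes. The threshold in $g$ that our proofs require is also very large, owing to the choice of $s$ and $\alpha$ in \S\ref{sec:other}. Finally, Jacobians make up a vanishing proportion of all isogeny classes, so these results do not determine the Galois group for a random curve of large genus over $\FF_q$.

\end{document}
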